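\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\bbe}{\mathbb{E}}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\avg}{avg}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\begin{document}

\title[Linear relations between unit fractions]{Linear relations between unit fractions with shifted prime denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every fixed $k\geq 8$, the equation $\frac{1}{p_0-1}=\frac{1}{p_1-1}+\cdots+\frac{1}{p_k-1}$ has infinitely many solutions in distinct primes. More generally, every homogeneous linear equation in at least nine variables which satisfies Rado's condition has a Zariski dense set of solutions in $\{\frac{1}{p-1}: p\textrm{ prime}\}$. We also prove that this set contains arbitrarily long arithmetic progressions.
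\end{abstract}

\maketitle

Sun \cite{Su} conjectured that every positive rational is a sum of distinct unit fractions $\frac{1}{p-1}$ with $p$ prime, and likewise for $\frac{1}{p+1}$. Bloom \cite{Bl} proved this using the Fourier analytic method of \cite{Cr,Bl0}, and Agrawal \cite{Ag} has since treated shifted Golomb primes. In Bloom's proof the representation is a random subset of a very large set of denominators, and so it says nothing about sums with a prescribed number of terms. Such sums are the subject of this paper.

A given rational is a sum of $k$ unit fractions in only finitely many ways. To have infinitely many solutions of a fixed length we must let the target vary too, which leads to the following problem.

\begin{question}\label{ques}
Which equations $c_1x_1+\cdots+c_sx_s=0$ have infinitely many solutions in distinct elements of $\{\frac{1}{p-1}:p\textrm{ prime}\}$?
\end{question}

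The expected answer is every equation with a solution in distinct positive integers $a_i$. Indeed, it suffices to find $K$ for which all the numbers $K/a_i+1$ are prime, and Dickson's conjecture predicts infinitely many such $K$.

The usual tools do not reach this unconditionally. For linear equations in the numbers $p-1$ themselves the circle method is available, and even colouring theorems are known \cite{LP,Le} (see also \cite{RT} for sum-product patterns). In Question~\ref{ques}, however, clearing denominators gives a form of degree $s-1$ in only $s$ variables. The Maynard--Tao method \cite{Ma} finds about $\frac14\log M$ primes among $M$ numbers $K/a_i+1$. This is too few even for equations with coefficients $\pm1$, since any $M$ positive integers include at least $\log M/\log 3$ which satisfy no such equation.

Our main result deals with all equations in at least nine variables which satisfy \emph{Rado's condition}, that some non-empty subset of the coefficients has sum zero. With more variables it also applies to colourings of the primes.

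\begin{theorem}\label{th-main}
Let $h\in\{-1,1\}$, and suppose that the primes are coloured with $r\geq 1$ colours. Let $s>8r$, and let $c_1,\ldots,c_s$ be non-zero integers satisfying Rado's condition. Let $\Phi$ be a polynomial which does not vanish identically on the hyperplane $\sum c_ix_i=0$. There are infinitely many monochromatic solutions in primes to
\[\frac{c_1}{p_1-h}+\cdots+\frac{c_s}{p_s-h}=0,\qquad \Phi\Big(\frac{1}{p_1-h},\ldots,\frac{1}{p_s-h}\Big)\neq 0.\]
In fact, for large $X$, the solutions with all $p_i\leq X$ give at least $X\exp(-O((\log X)^{1/3}))$ different values of $p_1$.
\end{theorem}

Taking $r=1$, the coefficients $1,-1,\ldots,-1$, and $\Phi=\prod_{i<j}(x_i-x_j)$, we obtain Egyptian fraction decompositions of any prescribed length from eight onwards.

\begin{corollary}\label{cor-one}
Let $k\geq 8$. There are $X^{1-o(1)}$ primes $p_0\leq X$ such that
\[\frac{1}{p_0-1}=\frac{1}{p_1-1}+\cdots+\frac{1}{p_k-1}\]
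for some distinct primes $p_1,\ldots,p_k\leq X$. The same is true with the denominators $p_i+1$.
\end{corollary}

For translation invariant patterns no restriction on the number of variables, the shift, or the number of colours is needed. We have the following analogue of the Green--Tao theorem \cite{GT}.

\begin{theorem}\label{th-ap}
Let $h\in\bbz\backslash\{0\}$ and $\ell\geq 3$. In any finite colouring of the primes there are infinitely many monochromatic tuples of distinct primes $p_1,\ldots,p_\ell$ such that
\[\frac{1}{p_1-h},\ \frac{1}{p_2-h},\ \ldots,\ \frac{1}{p_\ell-h}\]
is an arithmetic progression.
\end{theorem}

\begin{corollary}\label{cor-two}
Let $h\neq0$ and $s\geq 3$, and let $c_1,\ldots,c_s$ be non-zero integers with sum zero. Then $\sum\frac{c_i}{p_i-h}=0$ has infinitely many solutions in distinct primes. For example, this is true of $\frac{1}{p_1-1}+\frac{1}{p_2-1}=\frac{2}{p_3-1}$.
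\end{corollary}
\begin{proof}
Since $s\geq3$ the equation $\sum c_ia_i=0$ has a solution in distinct integers, which after a translation lie in $[1,\ell]$ for some $\ell$. The terms with indices $a_1,\ldots,a_s$ of any progression given by Theorem~\ref{th-ap} satisfy the same equation.
\end{proof}

The proofs begin with the substitution $a\mapsto K/a$, which Brown and R\"{o}dl \cite{BR} and Lefmann \cite{Lef} used to find monochromatic solutions to unit fraction equations. We choose a random, highly divisible, $K$ and study the set of $a\leq H$ for which $K/a+h$ is prime. If every $a\leq H$ had to divide $K$ then we would have $H\ll\log K$, and this set would be far too small. We ask only that the friable $a\leq H$ divide $K$. These still have positive density, and now $H$ can be any fixed power of $\log K$. We then show that
\begin{enumerate}
\item for most $K$ our set has a pseudorandom sieve majorant on $[1,H]$,
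\item on average over $K$ it has density almost $1/8$ relative to this majorant, and
\item relative density above $1/s$ on a suitable sequence of progressions forces a solution to any equation in $s$ variables satisfying Rado's condition.
\end{enumerate}
The use of a majorant follows Green \cite{Gr} and Green and Tao \cite{GT}. Step (3) combines information from many scales with Kneser's inequality, an idea from the work of Eberhard, Green, and Manners \cite{EGM} on sum-free sets. Eberhard \cite{Eb} found the threshold $\frac{1}{k+1}$ for the equation $x_0=x_1+\cdots+x_k$ in that setting. We need a version for sparse sets and general coefficients, which we prove by passing to a compact limit group, in the spirit of Szegedy \cite{Sz}.

These results fall short of a complete answer to Question~\ref{ques}. In particular we do not prove Corollary~\ref{cor-one} for $2\leq k\leq 7$. The constant $8$ arises because we sieve four linear forms at once, and lose the usual factor of $2$ in the sieve. The threshold in step (3) is sharp, since the open arc of length $\frac{1}{k+1}$ centred at $\frac{1}{2(k-1)}$ in $\bbr/\bbz$ contains no solution to $x_0=x_1+\cdots+x_k$.

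Sections~\ref{sec-proof} and \ref{sec-ap} deduce the two theorems from three number theoretic lemmas, whose proofs are given in Section~\ref{sec-nt}.

\section{Proof of Theorem~\ref{th-main}}\label{sec-proof}

Fix non-zero integers $c_1,\ldots,c_s$, with $s\geq 5$, and a non-empty set $I$ of indices with $\sum_{i\in I}c_i=0$. We write $e(x)=e^{2\pi ix}$ and $[H]=\{1,\ldots,H\}$. For $g:[H]\to\bbr$ let
\[T(g)=\frac{1}{H^{s-1}}\sum_{c_1a_1+\cdots+c_sa_s=0}g(a_1)\cdots g(a_s),\]
and define a norm by
\[\norm{g}^4=\frac{1}{H^3}\sum_{a_1+a_2=a_3+a_4}g(a_1)\cdots g(a_4)=\frac{1}{H^3}\int_0^1\Big|\sum_a g(a)e(a\theta)\Big|^4\,d\theta.\]
For $j\geq 1$ let $m_j(g)$ be the average of $g$ over the progression
\[D_j=\{1\leq a\leq H/j: j!\mid a\}.\]
The exponential sum over $D_j$ has $L^{4/3}$ norm $O(H^{1/4})$, and so by H\"{o}lder's inequality
\begin{equation}\label{eq-mj}
m_j(g)\ll_j\norm{g}.
\end{equation}

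We first record the form of Kneser's inequality that we need. We write $\mu$ for the Haar probability measure on any compact abelian group.

\begin{lemma}\label{lem-kneser}
Let $Y$ be a compact, connected, metrisable abelian group. If $g_1,\ldots,g_s:Y\to[0,1]$ are measurable and each has integral greater than $1/s$, then $g_1\ast\cdots\ast g_s(0)>0$.
\end{lemma}
\begin{proof}
Kneser \cite{Kn} proved that if $E,E'\subseteq Y$ have positive measure then $E+E'$ has inner measure at least $\min(1,\mu(E)+\mu(E'))$. The same bound holds for the set where $1_E\ast 1_{E'}>0$. To see this, take symmetric neighbourhoods $U_n$ shrinking to $0$. The density of $E$ in $x+U_n$ converges to $1_E(x)$ in $L^1$, and so, after passing to a subsequence, almost everywhere. The same holds for $E'$. If these densities tend to $1$ at $x\in E$ and $x'\in E'$ then $1_E\ast 1_{E'}(x+x')>0$, and we apply Kneser's inequality to the sets of such $x$ and $x'$.

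Each $g_i$ is positive on a set of measure greater than $1/s$. By induction $g_1\ast\cdots\ast g_{s-1}$ is positive on a set of measure greater than $1-1/s$, and this meets $\{x:g_s(-x)>0\}$ in a set of positive measure.
\end{proof}

The following is the combinatorial core of the argument.

\begin{proposition}\label{prop-limit}
Let $H_n\to\infty$, and suppose $G_n,V_n:[H_n]\to\bbr$ are such that
\begin{enumerate}
\item $0\leq G_n\leq V_n$,
\item $\norm{V_n-1}\to 0$, and
\item $\liminf_{n\to\infty} m_j(G_n)>1/s$ for infinitely many $j$.
\end{enumerate}
Then $\limsup_{n\to\infty} T(G_n)>0$.
\end{proposition}
\begin{proof}
Choose a prime $P_n$ with $H_n\sum\abs{c_i}<P_n\leq 2H_n\sum\abs{c_i}$ and regard $[H_n]$ as a subset of $\bbz/P_n\bbz$. Extend $G_n$ by $0$, and $V_n$ by $1$, to the whole group. Write $\avg$ for the average over this group and $\widehat{g}(\xi)=\avg_a g(a)e(-a\xi/P_n)$. By (2),
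\begin{equation}\label{eq-V}
\sum_\xi\big|\widehat{V_n}(\xi)-1_{\xi=0}\big|^4\to0.
\end{equation}
Fourth moments count additive quadruples, so (1) gives $\sum|\widehat{G_n}|^4\leq\sum|\widehat{V_n}|^4\ll 1$. By the choice of $P_n$ we also have
\begin{equation}\label{eq-T}
T(G_n)\geq \Big(\frac{H_n}{P_n}\Big)^{s-1}T(G_n)=\sum_\xi\prod_{i=1}^s\widehat{G_n}(c_i\xi).
\end{equation}

\emph{The limit function.} Fix a non-principal ultrafilter, along which all limits in $n$ will now be taken. The ultraproduct $\bbf$ of the fields $\bbz/P_n\bbz$ is a field of characteristic zero. For $\gamma=(\gamma_n)\in\bbf$ let $b(\gamma)=\lim\widehat{G_n}(\gamma_n)$. Then $\sum\abs{b(\gamma)}^4\ll1$, so $b$ has countable support. Let $\Gamma$ be the $\bbq$-span of $1$ and this support, and write $\Gamma=\bbq\oplus\Gamma_1$ as vector spaces. The dual of the discrete group $\Gamma$ is
\[Y=Y_0\times Y_1,\qquad Y_0=\widehat{\bbq},\quad Y_1=\widehat{\Gamma_1}.\]
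These groups are compact, connected, and metrisable. On each of them multiplication by a non-zero integer is a measure-preserving topological automorphism.

Let $t=\sum_\gamma t_\gamma\gamma$ be a non-negative trigonometric polynomial on $Y$, and put $t_n(a)=\sum_\gamma t_\gamma e(\gamma_na/P_n)$. This is real for a set of $n$ in the ultrafilter. Any sequence $a_n$ defines a point $x\in Y$ by $x(\gamma)=\lim e(\gamma_na_n/P_n)$, and $\lim t_n(a_n)=t(x)\geq0$. Hence $\lim\min t_n\geq 0$. Since $G_n$ and $V_n-G_n$ are non-negative with bounded averages, it follows using \eqref{eq-V} that
\[0\leq\lim\avg (G_nt_n)\leq\lim\avg (V_nt_n)=\int t\,d\mu.\]
Trigonometric polynomials are dense in $C(Y)$. By the Riesz and Radon--Nikodym theorems there is therefore a Borel function $g:Y\to[0,1]$ such that
\begin{equation}\label{eq-g}
\int gt\,d\mu=\lim\avg(G_nt_n)
\end{equation}
for every trigonometric polynomial $t$. In particular $\widehat{g}=b$ on $\Gamma$.

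Since $s\geq 5$, H\"{o}lder's inequality shows that those $\xi$ with $|\widehat{G_n}(c_1\xi)|\leq\epsilon$ contribute $O(\epsilon)$ to the sum in \eqref{eq-T}, and similarly with $b$ in place of $\widehat{G_n}$. There are only $O(\epsilon^{-4})$ other $\xi$. We may thus pass to the limit, obtaining
\begin{equation}\label{eq-count}
\lim T(G_n)\geq\sum_{\gamma\in\Gamma}\prod_{i=1}^s\widehat{g}(c_i\gamma)=\int_Z\prod_{i=1}^s g(z_i)\,d\mu(z),
\end{equation}
where $Z=\{z\in Y^s:\sum c_iz_i=0\}$. (Both the sum and the integral equal the value at $0$ of the convolution of the functions $g(\cdot/c_i)$.) It remains to prove that this integral is positive.

We have $Z=Z_0\times Z_1$, where $Z_0$ and $Z_1$ are the groups of solutions in $Y_0$ and $Y_1$. Let
\[E=\Big\{x\in Y_0:\int_{Y_1}g(x,y)\,d\mu(y)>\frac1s\Big\}.\]
For $x\in Z_0\cap E^s$ the inner integral over $Z_1$ is positive, by Lemma~\ref{lem-kneser} applied to the functions $y\mapsto g(x_i,y/c_i)$. It therefore suffices to show that $Z_0\cap E^s$ has positive measure in $Z_0$.

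\emph{The set $E$ near zero.} We claim that $E$ meets every neighbourhood of $0\in Y_0$ in a set of positive measure. Let $\tau=\lim H_n/P_n>0$ and
\[U_j=\Big\{x\in Y_0: x(1/j!)=e(v)\textrm{ for some }0<v\leq\frac{\tau}{j\cdot j!}\Big\}.\]
For fixed $q\in\bbq$ and large $j$ we have $x(q)=1+O(\abs{q}/j)$ on $U_j$, so any neighbourhood of $0$ contains $U_j$ for all large $j$. If $\gamma_n$ is the inverse of $j!$ modulo $P_n$ then $a\in D_j$ precisely when the fractional part of $\gamma_na/P_n$ lies in $(0,\frac{H_n}{j\cdot j!P_n}]$. Approximating the indicator function of an arc from above and below by trigonometric polynomials, we deduce from \eqref{eq-g} that the average of $g$ over $U_j\times Y_1$ is $\lim m_j(G_n)$. By (3) this exceeds $1/s$ for infinitely many $j$, and for these $j$ we have $\mu(E\cap U_j)>0$. This proves the claim.

\emph{Rado's condition.} Adding the same $x\in Y_0$ to all coordinates in $I$ is a translation of $Z_0$. Averaging over $x$, the measure of $Z_0\cap E^s$ equals
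\[\int_{Z_0}\mu\Big(\bigcap_{i\in I}(E-z_i)\Big)\prod_{i\notin I}1_E(z_i)\,d\mu(z).\]
By the continuity of translation in $L^1$ there is a neighbourhood $U$ of $0$ such that the first factor is positive whenever $z_i\in U$ for all $i\in I$. Fix $i_0\in I$. The coordinates $z_i$ with $i\neq i_0$ are independent and uniformly distributed, and $z_{i_0}$ is a continuous homomorphic image of them. Hence, if $U'\subseteq U$ is a small enough neighbourhood of $0$, the integrand is positive whenever $z_i\in E\cap U'$ for all $i\neq i_0$. By the claim this is a set of positive measure.
\end{proof}

In our application the averages $m_j$ are known only in expectation. The next proposition shows that this is enough.

\begin{proposition}\label{prop-random}
Let $r\geq1$, $\delta>r/s$, and $H_n\to\infty$. For each $n$ let $G_n^1,\ldots,G_n^r,V_n$ be random non-negative functions on $[H_n]$, defined on a finite probability space, such that
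\begin{enumerate}
\item $G_n=G_n^1+\cdots+G_n^r\leq V_n$,
\item $\bbe\norm{V_n-1}\to0$, and
\item $\bbe\, m_j(G_n)\to\delta$ for every $j$.
\end{enumerate}
If $\Omega_n$ are events with probability tending to $1$ then there is some $1\leq l\leq r$, and a choice of outcomes $\omega_n\in\Omega_n$, for which $\limsup T(G_n^l)>0$.
\end{proposition}
\begin{proof}
By Markov's inequality we may shrink $\Omega_n$ so that $\norm{V_n-1}=o(1)$ uniformly on $\Omega_n$. By \eqref{eq-mj} we always have
\[0\leq m_j(G_n)\leq 1+O_j(\norm{V_n-1}).\]
Hence (3) remains true after conditioning on $\Omega_n$, and $m_j(G_n^l)\leq 1+o(1)$ on $\Omega_n$.

Consider the random point $M_n=(\min(1,m_j(G_n^l)))_{j,l}$ of the compact metrisable space $[0,1]^{\mathbb{N}\times[r]}$, conditioned on $\Omega_n$. After passing to a subsequence its law converges weakly to a probability measure $\lambda$, and $\int\sum_lx_{j,l}\,d\lambda(x)=\delta$ for every $j$. By Fatou's lemma
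\[\int\limsup_{j\to\infty}\sum_lx_{j,l}\,d\lambda(x)\geq\delta.\]
There is therefore a point $x$ in the support of $\lambda$, and some $l$, with $\limsup_jx_{j,l}\geq\delta/r>1/s$. Every neighbourhood of $x$ contains $M_n$ with positive probability for all large $n$, so we can choose $\omega_n\in\Omega_n$ with $M_n(\omega_n)\to x$. Proposition~\ref{prop-limit} now applies to $G_n^l$ at these outcomes.
\end{proof}

We now construct the random functions, allowing any $h\neq 0$ for later use. Fix an integer $A\geq1$. Implied constants may depend on $h$ and $A$. For a large integer $N$ let
\[y=(\log N)^{1/3}\quad\textrm{and}\quad H=\lfloor(\log N)^A\rfloor.\]
Let $B=B(N)$ be a prime, tending to infinity with $N$, which is chosen in Section~\ref{sec-page} to avoid a possible exceptional zero. Let $\mathcal{P}$ be the set of primes $p\leq y$ with $p\nmid hB$, and let $S$ be the set of $a\in[H]$ with all prime factors in $\mathcal{P}$. Let $W$ be the product, over $p\in\mathcal{P}$, of the least power of $p$ exceeding $H$. By Chebyshev's estimate
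\begin{equation}\label{eq-W}
W\leq(yH)^{\pi(y)}\leq\exp(O(y)).
\end{equation}
For every $a\in S$ the quotient $W/a$ is an integer divisible by every prime in $\mathcal{P}$.

Choose an integer $u\in(N,2N]$ uniformly at random, and put
\[K=W(\abs{h}u+1)\quad\textrm{and}\quad L_a=\frac{K}{a}+h\quad(a\in S).\]
Each $L_a$ is coprime to $hW$, and
\begin{equation}\label{eq-recip}
\frac{1}{L_a-h}=\frac{a}{K}.
\end{equation}
Finally, with $\beta=\phi(\abs{h}W)/(\abs{h}W)$, let $F(a)=\beta\log N$ if $a\in S$ and $L_a$ is prime, and $F(a)=0$ otherwise. We need the following three facts, in which $o(1)$ refers to $N\to\infty$.

\begin{lemma}\label{lem-friable}
We have $\abs{S}\gg H$. If $h=\pm1$ then $\norm{1_S-\rho}=o(1)$ for some $\rho>0$ depending only on $A$.
\end{lemma}

\begin{lemma}\label{lem-primes}
Uniformly for $a\in S$ we have $\bbe F(a)=1+o(1)$.
\end{lemma}

\begin{lemma}\label{lem-sieve}
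Fix an integer $m\geq 1$ and $C>2m$. There is a function $\nu:S\to[0,\infty)$, depending on $K$, such that $F\leq C\nu$ and, uniformly for $k\leq m$ and $a_1,\ldots,a_k\in S$,
\[\bbe\,\nu(a_1)\cdots\nu(a_k)=\begin{cases}1+o(1)&\textrm{if the $a_i$ are distinct,}\\ O((\log N)^{m+4^m})&\textrm{otherwise.}\end{cases}\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Fix $8<C<s/r$ and $A>\max(260,s)$. Let $\nu$ be given by Lemma~\ref{lem-sieve} with $m=4$, extended by zero to $[H]$. If $a_1,\ldots,a_4\in S$ are distinct then expanding the product gives $\bbe\prod(\nu(a_i)-1)=o(1)$. Only $O(H^2)$ additive quadruples have a repeated entry, and so
\[\bbe\norm{\nu-1_S}^4=o(1)+O\Big(\frac{(\log N)^{260}}{H}\Big)=o(1).\]
By Lemma~\ref{lem-friable} the function $V=\nu/\rho$ therefore satisfies $\bbe\norm{V-1}=o(1)$.

Let $G=F/(C\rho)\leq V$, and write $G=G^1+\cdots+G^r$ according to the colour of the prime $L_a$. By Lemmas~\ref{lem-friable} and \ref{lem-primes}, together with \eqref{eq-mj}, for every fixed $j$
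\[\bbe\, m_j(G)=\frac1C+o(1),\qquad\textrm{where }\frac1C>\frac rs.\]

Call $K$ \emph{good} if there are $a_1,\ldots,a_s\in S$ with $\sum c_ia_i=0$ and $\Phi(a_1/K,\ldots,a_s/K)\neq0$ such that the $L_{a_i}$ are primes of the same colour. We claim that $K$ is good with probability $\gg1$ for all large $N$. If not, there is a sequence of $N$ along which $K$ fails to be good with probability tending to $1$. Proposition~\ref{prop-random} then gives arbitrarily large $N$, and values of $K$ which are not good, with $T(G^l)\gg1$. Since $G\ll\log N$, for such $K$ there are
\[\gg\frac{H^{s-1}}{(\log N)^s}\]
solutions to $\sum c_ia_i=0$ in which every $L_{a_i}$ is a prime of colour $l$. On the other hand, $\Phi(\cdot/K)$ restricts to a non-zero polynomial of bounded degree on the hyperplane, and so vanishes at only $O(H^{s-2})$ solutions. Since $A>s$ it follows that $K$ is good, a contradiction.

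There are thus $\gg N$ good values of $K$. By \eqref{eq-recip} each gives a solution of the required kind with all $p_i\leq 4WN$. Since $K=a_1(p_1-h)$, any given $p_1$ arises from at most $H$ values of $K$, and so we obtain $\gg N/H$ values of $p_1$. By \eqref{eq-W} we can take $N=X\exp(-O((\log X)^{1/3}))$ with $4WN\leq X$, which completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{th-ap}}\label{sec-ap}

Here Proposition~\ref{prop-limit} is replaced by the relative Szemer\'{e}di theorem of Green and Tao \cite{GT}, in the following form due to Conlon, Fox, and Zhao \cite{CFZ}.

\begin{theorem}[Relative Szemer\'{e}di theorem]\label{th-cfz}
For $\ell\geq3$ and $\delta>0$ there is $c>0$ with the following property. Let $P\to\infty$ through primes, and suppose that $\nu:\bbz/P\bbz\to[0,\infty)$ satisfies
\begin{equation}\label{eq-lf}
\avg\prod_{j=1}^\ell\ \prod_{\omega\in\{0,1\}^{[\ell]\backslash\{j\}}}\nu\Big(\sum_{i\neq j}(i-j)x_i^{(\omega_i)}\Big)^{n_{j,\omega}}=1+o(1)
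\end{equation}
for every choice of $n_{j,\omega}\in\{0,1\}$, where the average is over all $x_i^{(0)},x_i^{(1)}\in\bbz/P\bbz$. If $0\leq g\leq\nu$ and $\avg g\geq\delta$ then, for large $P$,
\[\avg_{x,d}\,g(x)g(x+d)\cdots g(x+(\ell-1)d)\geq c.\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th-ap}]
Let $m=\ell2^\ell$, $C=2m+1$, and $A=m+4^m+1$. Choose a prime $P\in(2H,4H]$, and extend the function $\nu$ from Lemma~\ref{lem-sieve} to $\bbz/P\bbz$ by giving it the value $1$ outside $S$. The estimates of that lemma then hold for all $a_i\in\bbz/P\bbz$.

Both the left-hand side of \eqref{eq-lf} and its square are averages of a product of values of $\nu$ at no more than $m$ distinct linear forms. Two of these forms take the same value only at a proportion $O(1/P)$ of the points. By Lemma~\ref{lem-sieve} and the choice of $A$, both averages have expectation $1+o(1)$. Chebyshev's inequality gives an event $\Omega$, of probability $1-o(1)$, on which all the conditions \eqref{eq-lf} hold uniformly.

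By Lemmas~\ref{lem-friable} and \ref{lem-primes} we have $\bbe\avg F\gg1$. Since $F\leq C\nu$ and $\bbe(\avg\nu)^2\ll1$, the complement of $\Omega$ contributes $o(1)$ to this expectation. We may therefore fix $K$ in $\Omega$ with $\avg F\gg1$. For some colour, the restriction $g$ of $F/C$ to those $a$ for which $L_a$ has this colour satisfies $\avg g\gg 1$.

We apply Theorem~\ref{th-cfz} to $g$. The terms with $d=0$ contribute $O((\log N)^\ell/P)=o(1)$, so the support of $g$ contains a non-trivial progression $a_1,\ldots,a_\ell$ modulo $P$. Since $P>2H$ this is also a progression in the integers. By \eqref{eq-recip} the primes $p_i=L_{a_i}$ are as required. They all exceed $N$, so there are infinitely many such tuples.
\end{proof}

\section{Number theoretic ingredients}\label{sec-nt}

We now prove Lemmas~\ref{lem-friable}, \ref{lem-primes}, and \ref{lem-sieve}. All three follow from classical methods.

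\subsection{Uniformity of friable integers}

Let $S_0$ be the set of positive integers with no prime factor exceeding $y$. Since $\log H/\log y\to3A$, we are in the range where $S_0$ has positive density. A theorem of Buchstab \cite{Bu} (see also \cite[Section 6]{HT}) gives, for fixed $q$, $b$, and $0<v\leq1$,
\begin{equation}\label{eq-buch}
\#\{a\leq vH:a\in S_0,\ a\equiv b\ (\mathrm{mod}\ q)\}=\frac{\rho vH}{q}+o(H),
\end{equation}
where $\rho>0$ is the value of Dickman's function at $3A$. (The case $(b,q)>1$ follows on dividing by $(b,q)$.)

We also use the estimate of Montgomery and Vaughan \cite[Corollary 1]{MV}. If $f$ is multiplicative with $\abs{f}\leq1$, and $\abs{\theta-b/q}\leq q^{-2}$ with $(b,q)=1$ and $2\leq Q\leq q\leq H/Q$, then
\begin{equation}\label{eq-mv}
\sum_{a\leq H}f(a)e(a\theta)\ll\frac{H}{\log H}+\frac{H(\log Q)^{3/2}}{Q^{1/2}}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem-friable}]
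Only $o(H)$ elements of $[H]$ are divisible by $B$, so the first claim follows from \eqref{eq-buch} with $q=\abs{h}$ and $b=1$. For the second claim, by Parseval's identity it suffices to prove that
\[\sup_\theta\Big|\sum_{a\leq H}(1_{S_0}(a)-\rho)e(a\theta)\Big|=o(H).\]
Fix a large $Q$. By Dirichlet's approximation theorem there is a reduced fraction $b/q$ with $q\leq H/Q$ and $\abs{\theta-b/q}\leq Q/(qH)$. If $q<Q$ then the sum is $o(H)$, uniformly in $\theta$, by \eqref{eq-buch} and partial summation. If $q\geq Q$ then we apply \eqref{eq-mv} to both $1_{S_0}$ and the constant function $1$. The result follows on letting $Q\to\infty$.
\end{proof}

\subsection{Primes in arithmetic progressions}\label{sec-page}

We use the following standard form of the prime number theorem in progressions (see \cite[Chapters 14 and 20]{Da}).

\begin{theorem}[Page]\label{th-page}
There is an absolute constant $c>0$ such that, for all large $N$, the estimate
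\[\sum_{\substack{p\leq x\\ p\equiv b\ (\mathrm{mod}\ q)}}\log p=\frac{x}{\phi(q)}+O\big(x\exp(-2c\sqrt{\log N})\big)\]
holds whenever $N\leq x\leq N^2$, $q\leq\exp(c\sqrt{\log N})$, and $(b,q)=1$, except possibly when $q$ is a multiple of a single integer $q_0=q_0(N)$. If $q_0$ exists then it is the conductor of a real primitive character, and $q_0\geq(\log N)^{1/2}$.
\end{theorem}

We take $B$ to be the largest prime factor of $q_0$, or any prime exceeding $N$ if $q_0$ does not exist. The odd part of $q_0$ is square-free and $16\nmid q_0$, so $B\to\infty$ as required.

\begin{proof}[Proof of Lemma~\ref{lem-primes}]
We have $L_a=qu+b$ with $q=\abs{h}W/a$ and $b=W/a+h$. The modulus $q$ has the same prime factors as $hW$. Hence $(b,q)=1$ and $\phi(q)=\beta q$, and $B\nmid q$ for large $N$. By \eqref{eq-W} we have $q\leq\exp(O((\log N)^{1/3}))$. By Theorem~\ref{th-page} the number of $u\in(N,2N]$ for which $qu+b$ is prime is
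\[(1+o(1))\frac{qN}{\phi(q)\log(qN)}=(1+o(1))\frac{N}{\beta\log N},\]
uniformly in $a$.
\end{proof}

\subsection{The sieve majorant}

We use the smoothed Goldston--Y\i ld\i r\i m weights, following \cite[Appendix D]{GT2}. Our linear forms have large coefficients and the constant matters, so we include the calculation.

\begin{proof}[Proof of Lemma~\ref{lem-sieve}]
Let $f:\bbr\to\bbr$ be smooth and compactly supported, with $f(0)=1$ and $f(x)=0$ for $x\geq1$, and put $J=\int_0^\infty f'(x)^2\,dx$. By approximating $1-x$ on $[0,1]$ we can make $J$ arbitrarily close to $1$. Since $C>2m$ we can therefore fix $f$ and $0<\eta<\frac{1}{2m}$ with $J/\eta\leq C$. Let $R=N^\eta$ and
\[\nu(a)=\frac{\beta\log R}{J}w(L_a),\qquad w(n)=\Big(\sum_{d\mid n}\mu(d)f\Big(\frac{\log d}{\log R}\Big)\Big)^2,\]
where $\mu$ now denotes the M\"{o}bius function. If $L_a$ is prime then $w(L_a)=1$, and hence $F\leq C\nu$.

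No prime dividing $hW$ divides any $L_a$. For $p\nmid hW$ we have $p\mid L_a$ if and only if $K\equiv-ha\pmod p$, which confines $u$ to one residue class modulo $p$. Thus, for square-free $d_i,d_i'$, the probability that $[d_i,d_i']\mid L_{a_i}$ for all $1\leq i\leq k$ is
\[\prod_{p\mid d_1d_1'\cdots d_kd_k'}g_p+O(1/N).\]
Here $g_p=1/p$ if $p\nmid hW$ and all the $a_i$ with $p\mid d_id_i'$ are congruent modulo $p$, and $g_p=0$ otherwise. When we expand $\bbe\prod w(L_{a_i})$ the error terms total $O(R^{2m}/N)$, which is a negative power of $N$. The main terms total
\[\ll\prod_{p\leq R}\Big(1+\frac{4^m}{p}\Big)\ll(\log N)^{4^m}.\]
This proves the second estimate of the lemma.

Suppose now that the $a_i$ are distinct, and let $\Delta=\prod_{i<j}(a_i-a_j)$. Write $e^xf(x)=\int\psi(\xi)e^{-ix\xi}\,d\xi$, where $\psi$ is a Schwartz function, so that
\[f\Big(\frac{\log d}{\log R}\Big)=\int\psi(\xi)d^{-z}\,d\xi,\qquad z=\frac{1+i\xi}{\log R}.\]
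The sum of the main terms is
\[\int_{\bbr^{2k}}\prod_{p\nmid hW}E_p\ \prod_{j=1}^k\psi(\xi_j)\psi(\xi_j')\,d\xi_j\,d\xi_j',\]
where
\[E_p=1-\sum_{j=1}^k\big(p^{-1-z_j}+p^{-1-z_j'}-p^{-1-z_j-z_j'}\big)+O\big(1_{p\mid\Delta}\,p^{-1-1/\log R}\big).\]
The Euler product is always at most $(\log R)^{O(1)}$ in absolute value. We may therefore restrict to $\abs{\xi_j},|\xi_j'|\leq(\log R)^{1/2}$, with an error smaller than any negative power of $\log R$. We also have
\[E_p=\Big(1+O\Big(\frac{1}{p^2}+\frac{1_{p\mid\Delta}}{p}\Big)\Big)\prod_{j=1}^k\frac{(1-p^{-1-z_j})(1-p^{-1-z_j'})}{1-p^{-1-z_j-z_j'}}.\]
Every prime $p\nmid hW$ either equals $B$ or exceeds $y$. Since $0<\abs{\Delta}\leq y^{O(1)}$, only $O(1)$ of them divide $\Delta$. The product over $p\nmid hW$ of the first factors is therefore $1+o(1)$, uniformly in the $a_i$. Furthermore, if $\Re z>0$ and $\abs{z}\ll(\log R)^{-1/2}$ then $\abs{z}\log y=o(1)$, and so
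\[\prod_{p\nmid hW}(1-p^{-1-z})=\frac{1}{\zeta(1+z)}\prod_{p\mid hW}(1-p^{-1-z})^{-1}=(1+o(1))\frac{z}{\beta}.\]
It follows that in the restricted range
\[\prod_{p\nmid hW}E_p=\frac{1+o(1)}{(\beta\log R)^k}\prod_{j=1}^k\frac{(1+i\xi_j)(1+i\xi_j')}{2+i\xi_j+i\xi_j'}.\]
By the rapid decay of $\psi$ we can now remove the restriction again. Finally,
\begin{align*}
\iint\psi(\xi)\psi(\xi')\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\,d\xi\,d\xi'
&=\int_0^\infty\Big(\int\psi(\xi)(1+i\xi)e^{-x(1+i\xi)}\,d\xi\Big)^2dx\\
&=\int_0^\infty f'(x)^2\,dx=J.
\end{align*}
Hence $\bbe\prod w(L_{a_i})=(1+o(1))(J/(\beta\log R))^k$, which is the first estimate of the lemma.
\end{proof}

\end{document}
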